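\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\WF}{\mathrm{WF}_A}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{df}[teo]{Definition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}

\title{\bf INSIDE-OUTSIDE DUALITY AND A CHARACTERIZATION OF ELLIPSOIDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that ellipsoids are the only smooth bounded domains in which every Dirichlet wave is the restriction of a free wave, and the only ones whose eigenfunctions are superpositions of real plane waves with subexponential amplitudes.
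\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $\Omega$ be a bounded domain of $\R^n$, $n\geq2$. In \cite{DS92} Doron and Smilansky conjectured a duality between the Dirichlet problem inside $\Omega$ and scattering outside it. They regarded an eigenfunction and a scattering state as two parts of a single solution of the Helmholtz equation. Eckmann and Pillet \cite{EP95} proved a weak form of this duality in the plane. The strong form requires each eigenfunction, of eigenvalue $k^2$, to be a superposition of real plane waves
$$
u(x)=\int_{|\omega|=1}e^{ikx\cdot\omega}g(\omega)\,d\omega .
$$
This is true for discs, ellipses and rectangles. It fails in examples of \cite{Be94,EP95}, and Berry \cite{Be94} explained that evanescent waves can be imitated by real ones only at the price of exponentially large amplitudes (see also \cite{DE95}). Gutkin \cite{Gu03} obtained an obstruction for non convex planar domains with a suitable periodic orbit, but his argument does not apply to convex domains. For polytopes, the extension of eigenfunctions leads to the alcoves of reflection groups \cite{Be80,RB21}.

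These works leave open which smooth domains have the strong duality. We answer the question in every dimension under a growth condition on the amplitudes, and without any such condition for its time dependent form. Namely, for $\partial\Omega$ smooth, each of the following properties holds if and only if $\Omega$ is an ellipsoid:
\begin{itemize}
\item every solution of finite energy of the Dirichlet wave equation in $\Omega\times\R$ extends to a solution of the wave equation in $\R^{n+1}$;
\item a subsequence of density one of the normalized eigenfunctions $u_j$ extends to solutions of the Helmholtz equation in $\R^n$, of size at most $e^{o(k_j)}$ on each ball.
\end{itemize}
We assume neither convexity nor anything about the billiard flow. Rectangles show that smoothness is needed. We do not decide whether the strong duality, with no bound at all on the amplitudes, forces $\Omega$ to be an ellipsoid.

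The proof has two steps. The extended eigenfunctions vanish on a complex hypersurface $V\supset\partial\Omega$. We first show, by a Cauchy-Kowalevskaya estimate with a large parameter, that a ray carrying analytic singularities cannot cross $V$ at a non real point. Then we construct waves whose singular rays in $\Omega$ lie in a prescribed small set. It follows that a line through $\Omega$ meets $V$ only at the two ends of its chord, so that $V$ is a quadric. Analytic wave front sets were applied to stationary sets of waves in \cite{AQ96}, and complex points of the boundary play a role in recent work on penetrable non scattering obstacles (see \cite{CV26}).\\

The paper is arranged in four sections.

\textbf{Section \ref{s1}} collects the facts we use on analytic singularities.

\textbf{Section \ref{s2}} introduces the hypersurface $V$ and a class of free waves vanishing on it.

\textbf{Section \ref{s3}} carries out the two steps above and determines the real points of $V$.

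\textbf{Section \ref{s4}} states the theorem and completes its proof, including polynomial bounds for the amplitudes in an ellipsoid.

\section{Analytic singularities}\label{s1}

This section fixes our language for exponential estimates and quotes two results on the analytic wave front set. Our source is \cite{Sj82}. We write $B_r$ for the real open ball of radius $r$ centered at $0$, $\Sp$ for the unit sphere of $\R^n$, and $\Box=\partial_t^2-\Delta_x$.

\subsection{Exponentially small families}

Let $(f_\lambda)$ be holomorphic functions on an open set $U\subset\C^d$, where $\lambda$ runs over an unbounded subset of $(0,\infty)$. Let $H:U\to\R$ be continuous.

\begin{df} The family $(f_\lambda)$ has weight $H$ if
$$
\limsup_{\lambda\to\infty}\ \sup_K\,(\lambda^{-1}\log|f_\lambda|-H)\leq0
$$
for every compact $K\subset U$. It is small at $X$ if this upper limit is negative for some neighborhood $K$ of $X$.
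\end{df}

The next lemma is a familiar form of propagation along complex curves (compare \cite{HT83}).

\begin{lem}\label{propag} Suppose that $(f_\lambda)$ has weight $H$. Let $D\subset\C$ be a connected open set and $h:D\to U$ a holomorphic map with $H\circ h$ harmonic. If $(f_\lambda)$ is small at one point of $h(D)$, it is small at all of them.
\end{lem}
\begin{proof} As $\mu\to\infty$, the upper regularizations of $\sup_{\lambda\geq\mu}\lambda^{-1}\log|f_\lambda|$ decrease to a plurisubharmonic function $\Phi\leq H$, possibly equal to $-\infty$. By upper semicontinuity, the family is small at $X$ exactly when $\Phi(X)<H(X)$. Apply the maximum principle to $(\Phi-H)\circ h$.
\end{proof}

\subsection{Wave front set and reflection}

Let $w$ be a smooth function on $\R^d$ and let $\chi\in C_c^\infty(\R^d)$ be equal to $1$ near $X$. The entire functions
$$
e^{\Delta/2\lambda}(\chi w)(Z)=\Big(\frac{\lambda}{2\pi}\Big)^{d/2}\int e^{-\lambda(Z-Y)^2/2}\chi(Y)w(Y)\,dY
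$$
have weight $|\im Z|^2/2$.

\begin{teo}[\cite{Sj82}]\label{fbi} Let $\Xi\in\R^d\setminus\{0\}$. Then $(X,\Xi)\notin\WF(w)$ if and only if this family is small at $X-i\Xi$. If this holds for all $\Xi\neq0$, then $w$ is analytic near $X$.
\end{teo}

We also use the law of transversal reflection.

\begin{teo}[\cite{Sc77,Sj80}]\label{refl} Let $\Sigma$ be a germ of real analytic hypersurface at $x\in\R^n$, with unit normal $\nu$ at $x$. Let $w$ be a smooth solution of $\Box w=0$ near $(x,t)$ which vanishes on $\Sigma\times\R$. Let $\omega\in\Sp$, $\omega\cdot\nu\neq0$, and set $\omega'=\omega-2(\omega\cdot\nu)\nu$. Then $(x,t;\omega,-1)\in\WF(w)$ if and only if $(x,t;\omega',-1)\in\WF(w)$.
\end{teo}

Our functions will satisfy no bound at infinity. The following lemma makes up for this.

\begin{lem}\label{heat} Let $r\geq1$ and fix $\chi\in C_c^\infty(B_{4r})$ with $\chi=1$ on $B_{3r}$. Let $0<\sigma\leq1$ and let $U$ be a smooth solution of $\partial_sU=\Delta U$ on $\R^d\times[0,\sigma]$. Then $U(\cdot,\sigma)$ extends holomorphically to $\{|Z|<r\}$, where
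$$
|U(Z,\sigma)-e^{\sigma\Delta}(\chi U(\cdot,0))(Z)|\leq C\sup_{B_{4r}\times[0,\sigma]}|U|,
$$
with $C$ independent of $U$ and $\sigma$.
\end{lem}
\begin{proof} Apply Duhamel's formula to $(\partial_s-\Delta)(\chi U)=U\Delta\chi-2\,\mathrm{div}(U\nabla\chi)$ and integrate by parts. For $Y\in\mathrm{supp}\,\nabla\chi$ we have $\re(Z-Y)^2\geq3$. Hence the heat kernel and its gradient at $Z-Y$ are bounded for all times in $(0,1]$.
\end{proof}

\section{Free waves vanishing on the boundary}\label{s2}

Here we state the hypothesis in force in Sections \ref{s2} and \ref{s3}, and attach to it a complex hypersurface and a class of waves.

\subsection{The complexified boundary}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with $C^\infty$ boundary. Let $(u_j)_{j\geq1}$ be a real orthonormal basis of $L^2(\Omega)$ with $\Delta u_j=-k_j^2u_j$, $u_j|_{\partial\Omega}=0$ and $0<k_1\leq k_2\leq\cdots$. Weyl's law reads
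$$
\#\{j:k_j\leq\lambda\}\sim(2\pi)^{-n}|\Omega||B_1|\lambda^n.
$$

\begin{df} A set $J$ of indices is subexponential if each $u_j$, $j\in J$, extends to a solution of $\Delta u_j=-k_j^2u_j$ in $\R^n$, and if for all $R,\varepsilon>0$ there is $C$ such that
$$
\sup_{B_R}|u_j|\leq Ce^{\varepsilon k_j}\qquad(j\in J).
$$
\end{df}

Until the end of Section \ref{s3}, $J$ is a subexponential set of upper density one, that is, $\limsup_{N\to\infty}\#(J\cap[1,N])/N=1$.

\begin{lem}\label{growth} The functions $u_j$, $j\in J$, are entire. For all $r,\varepsilon>0$ there is $C$ such that $|u_j(z)|\leq Ce^{k_j(|\im z|+\varepsilon)}$ for $|z|<r$ and $j\in J$.
\end{lem}
\begin{proof} Apply Lemma \ref{heat} to $U=e^{-sk_j^2}u_j$. It shows that $u_j$ is entire and that, for $r\geq1$ and $|z|<r$,
$$
|u_j(z)|\leq Ce^{\sigma k_j^2+|\im z|^2/4\sigma}\sup_{B_{4r}}|u_j|.
$$
For large $j$ take $\sigma=(|\im z|+\varepsilon)/2k_j$.
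\end{proof}

Let $V$ be the union of the irreducible components of dimension $n-1$ of the analytic set $\{z\in\C^n:u_j(z)=0\text{ for all }j\in J\}$.

\begin{lem} The boundary $\partial\Omega$ is real analytic and contained in $V$. The ideal of $V$ is generated by an entire function $\psi$ which is real on $\R^n$.
\end{lem}
\begin{proof} A $C^\infty$ manifold contained in a real analytic set of the same dimension is analytic \cite[Chapter VI, Proposition 3.11]{Ma66}. So $\partial\Omega$ is analytic, and all $u_j$, $j\in J$, vanish on its local complexification. This gives $\partial\Omega\subset V$.

The second Cousin problem in $\C^n$ provides a generator $\psi_0$. Write $f^*(z)=\overline{f(\bar z)}$. Since $V$ is invariant by conjugation, $\psi_0^*=e^g\psi_0$ with $g$ entire. The function $g+g^*$ takes values in $2\pi i\mathbb Z$ and is real on $\R^n$, so it vanishes. Take $\psi=e^{g/2}\psi_0$.
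\end{proof}

The proof of the next lemma is the argument of Brelot and Choquet \cite{BC55} on divisors of harmonic polynomials.

\begin{lem}\label{ball} Suppose that $x\in V\cap\R^n$ lies on the boundary of a real open ball disjoint from $V$. Then $d\psi(x)\neq0$.
\end{lem}
\begin{proof} Fix $j\in J$. Let $p$ and $\psi_m$ be the lowest homogeneous terms of $u_j$ and $\psi$ at $x$, with $m=\deg\psi_m\geq1$. Then $p$ is harmonic and $p=\psi_mq$ for a real polynomial $q$. By hypothesis $\psi_m$ does not change sign in a half-space $\{y:e\cdot y>0\}$. Set $\ell=1$ if $m$ is even and $\ell(y)=e\cdot y$ if $m$ is odd. Then $\ell\psi_m$ does not change sign in $\R^n$, so $\int_{\Sp}p\,\ell q\neq0$. But $p$ is orthogonal on $\Sp$ to all polynomials of lower degree. Hence $\deg\ell\geq m$, and $m=1$.
\end{proof}

\subsection{Admissible waves}

\begin{df} An admissible wave is a sum $w=\sum_{j\in J}a_ju_j(x)e^{-ik_jt}$ such that $\sum|a_j|k_j^N\sup_{B_R}|u_j|<\infty$ for all $N$ and $R$.
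\end{df}

By elliptic estimates the sum converges in $C^\infty(\R^{n+1})$. It solves $\Box w=0$ and vanishes on $(V\cap\R^n)\times\R$. The $a_j$ are bounded. For $\lambda\geq1$ set
$$
F_\lambda(x,t)=\sum_{j\in J}a_je^{-k_j^2/\lambda}u_j(x)e^{-ik_jt}.
$$
These are entire solutions of $\Box F_\lambda=0$ which vanish on $V\times\C$. By Lemma \ref{growth} and the convergence of $\sum e^{-\varepsilon k_j}$, they have weight
\begin{equation}\label{weight}
H(x,t)=\max_{\kappa\geq0}\big(\kappa(|\im x|+\im t)-\kappa^2\big)=\tfrac14(|\im x|+\im t)_+^2 .
\end{equation}

A \emph{ray} is a map $\gamma(t)=y+t\omega$ with $(y,\omega)\in\R^n\times\Sp$. We identify $\gamma$ with $(y,\omega)$, so the origin of time matters. We call $\gamma$ \emph{singular} for $w$ if $(y,0;\omega,-1)\in\WF(w)$.

\begin{prop}\label{rays} Let $w$ be an admissible wave and $\gamma=(y,\omega)$ a ray.
\begin{itemize}
\item[(i)] Every $(x,t;\xi,\tau)\in\WF(w)$ satisfies $\tau=-|\xi|$.
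\item[(ii)] Let $\im\zeta<0$. Then $\gamma$ is singular if and only if $(F_\lambda)$ is not small at $X_\gamma(\zeta)=(\gamma(\zeta),\zeta+2i)$.
\item[(iii)] Let $t\in\R$. Then $\gamma$ is singular if and only if $(\gamma(t),t;\omega,-1)\in\WF(w)$.
\end{itemize}
\end{prop}
\begin{proof} The function $\sum a_je^{-2sk_j^2}u_j(x)e^{-ik_jt}$ solves the heat equation in $\R^{n+1}$ with initial value $w$. By Lemma \ref{heat}, $F_\lambda$ differs by $O(1)$ from $e^{\Delta/2\lambda}(\chi w)$ on any given compact set, for a suitable $\chi$. So we may use $F_\lambda$ in Theorem \ref{fbi}.

At $(x,t)-i(\xi,\tau)$ we have $H=(|\xi|-\tau)_+^2/4$. This is less than $(|\xi|^2+\tau^2)/2$ unless $\tau=-|\xi|$, which proves (i). Next, $H\circ X_\gamma=1$ on the lower half-plane. At the point $X_\gamma(t-i)=(\gamma(t),t)-i(\omega,-1)$ the weight of Theorem \ref{fbi} also equals $1$. So (ii) and (iii) follow from Lemma \ref{propag}.
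\end{proof}

Suppose that $\gamma$ crosses $V$ transversally at a real time $t$, at a point where $d\psi\neq0$. The \emph{reflected ray} is the ray which has the same position at time $t$ and the mirror direction. By (iii) and Theorem \ref{refl}, it is singular if and only if $\gamma$ is.

\section{Singular rays}\label{s3}

We now show that singular rays avoid the non real points of $V$, and that they can be placed almost at will in $\Omega$. Together these facts restrict the shape of $V$.

\subsection{Complex intersections}

\begin{lem}\label{ck} Let $P$ be a differential operator of order two with holomorphic coefficients near $0\in\C^d$. There are $r_0,c>0$ with the following property. Let $0<r\leq r_0$ and $\lambda>0$. Let $G$ be holomorphic on $\{\max|z_i|<r\}$, with
$$
|G|\leq M,\qquad\lambda\partial_1G=PG,\qquad G|_{z_1=0}=0.
$$
Then $|G(z)|\leq6Me^{-c\lambda r}$ for $\sum|z_i|\leq r/2$.
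\end{lem}
\begin{proof} Write $P=\sum a_\beta\partial^\beta$. Choose $A\geq1$ with $\sum_\beta|\partial^\alpha a_\beta(0)|\leq A^{|\alpha|+1}|\alpha|!$ for all $\alpha$, and set $r_0=1/2A$. Let $m_p=\max_{|\alpha|=p}|\partial^\alpha G(0)|$. We claim that for all $p,N\geq0$
\begin{equation}\label{ind}
m_p\leq M(2A/\lambda)^N(p+N)!\,r^{-p-N}.
\end{equation}
For $N=0$ this is Cauchy's inequality. Assume it for $N$. If $\alpha_1=0$ then $\partial^\alpha G(0)=0$. Otherwise $\partial^\alpha G$ is a derivative of order $|\alpha|-1$ of $PG/\lambda$. Leibniz's rule therefore gives
$$
m_p\leq\frac1\lambda\sum_{q=0}^{p-1}\frac{(p-1)!}{(p-1-q)!}A^{q+1}\max_{l\leq p+1-q}m_l .
$$
The right side of \eqref{ind} increases with $p$. Moreover
$$
\frac{(p-1)!}{(p-1-q)!}(p+1+N-q)!\leq(p+1+N)!,\qquad\sum_{q\geq0}(Ar)^q\leq2.
$$
This proves \eqref{ind} for $N+1$. Summing the Taylor series, we get for $\sum|z_i|\leq r/2$
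$$
|G(z)|\leq M\Big(\frac{2A}{\lambda r}\Big)^N\sum_{p\geq0}\frac{(p+N)!}{2^p\,p!}\leq2M\Big(\frac{4AN}{\lambda r}\Big)^N.
$$
Take $c=1/4eA$ and $N=\lfloor c\lambda r\rfloor$.
\end{proof}

\begin{prop}\label{complex} If $\zeta\mapsto\psi(\gamma(\zeta))$ has a simple non real zero, then $\gamma$ is not singular for any admissible wave.
\end{prop}
\begin{proof} Let $\gamma=(y,\omega)$. As $\psi$ is real on $\R^n$, there is a simple zero $\zeta_0$ with $\im\zeta_0<0$. Set $X_0=(x_0,t_0)=X_\gamma(\zeta_0)$ and $\theta(x,t)=\omega\cdot(x-x_0)-(t-t_0)$. The vector $\im x_0$ is a negative multiple of $\omega$. So $H$ is smooth near $X_0$, and
$$
H(X)=1-\im\theta(X)+O(|X-X_0|^2).
$$
Hence $G_\lambda=e^{-\lambda-i\lambda\theta}F_\lambda$ has weight $C|X-X_0|^2$ near $X_0$. It vanishes on $V\times\C$, and the wave equation becomes
$$
2i\lambda(\partial_t+\omega\cdot\nabla_x)G_\lambda=\Box G_\lambda .
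$$
Since $\omega\cdot\nabla\psi(x_0)\neq0$, there are holomorphic coordinates centered at $X_0$ in which $\partial_t+\omega\cdot\nabla_x=\partial_1$ and $V\times\C=\{z_1=0\}$. Lemma \ref{ck} gives
$$
|G_\lambda|\leq6\exp\big(\lambda(C'r^2-cr+o(1))\big)\qquad\text{for }\textstyle\sum|z_i|\leq r/2 .
$$
Fixing $r$ small, we see that $(F_\lambda)$ is small at $X_0$. We conclude by Proposition \ref{rays}.
\end{proof}

\subsection{Waves with prescribed singular rays}

We obtain these waves by counting dimensions. The constant in the following lemma matches the one in Weyl's law.

\begin{lem}\label{count} Let $K\subset\C^n$ be compact. For a sequence $\lambda\to\infty$, let $E_\lambda$ be spaces of entire functions with $\liminf\lambda^{-n}\dim E_\lambda>(4\pi)^{-n}|K|$. Then for large $\lambda$ there are subspaces $0\neq E'_\lambda\subset E_\lambda$ such that any family $f_\lambda\in E'_\lambda$ of weight $|\im z|^2/4$ is small at every point of $K$.
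\end{lem}
\begin{proof} By Vitali's covering theorem and compactness, $K$ is covered by finitely many polydiscs $D=\{\max|z_i-a_i|<\rho\}$ of total volume as close to $|K|$ as we wish. Choose them, and $\vartheta>1$, so that
$$
(4\pi)^{-n}\vartheta^{2n}\sum|D|<\liminf\lambda^{-n}\dim E_\lambda .
$$
For each $D$ write $|\im z|^2/4=|z-a|^2/8+\re q(z)$ with $q$ a polynomial, and set $p=\lceil\lambda\vartheta^2\rho^2/4\rceil$. Let $\Pi_i$ truncate a Taylor series at $a$ to the terms of degree $<p$ in $z_i-a_i$. Define $E'_\lambda$ by the conditions $\Pi_1\cdots\Pi_n(e^{-\lambda q}f)=0$, for all $D$. Each $D$ imposes $p^n\sim(4\pi)^{-n}\vartheta^{2n}|D|\lambda^n$ linear equations, so $E'_\lambda\neq0$.

Now fix $D$ and let $g=e^{-\lambda q}f_\lambda$. Then $g=\sum_ig_i$ with $g_i=(1-\Pi_i)\Pi_{i-1}\cdots\Pi_1g$. On each torus centered at $a$, Cauchy's inequalities give $\sup|g_i|\leq(p+1)^n\sup|g|$. Since $g_i$ is divisible by $(z_i-a_i)^p$, we can apply Schwarz's lemma in the disc $|z_i-a_i|\leq\vartheta\rho$. For $z\in D$ and $s=|z_i-a_i|/\vartheta\rho<1/\vartheta$, it yields
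$$
\lambda^{-1}\log|g_i(z)|\leq\frac{|z-a|^2}8+\frac{\vartheta^2\rho^2}4\Big(\log s+\frac{1-s^2}2\Big)+o(1).
$$
The expression in parentheses is strictly increasing on $(0,1]$ and vanishes at $1$. So it is bounded above by a negative constant on $D$.
\end{proof}

\begin{prop}\label{local} Let $O\subset\Omega\times\Sp$ be open and non empty. There is an admissible wave whose singular rays in $\overline\Omega\times\Sp$ form a non empty subset of $O$.
\end{prop}
\begin{proof} (i) \emph{Construction.} By Weyl's law and the hypothesis on $J$, there are $\lambda_m\geq1$ with $\lambda_{m+1}\geq4\lambda_m$ and $\#\{j\notin J:k_j\leq\lambda_m\}=o(\lambda_m^n)$. Set $\Gamma=\{\xi\in\R^n:1/2\leq|\xi|\leq1\}$ and
\begin{align*}
J_m&=\{j\in J:\lambda_m/2\leq k_j\leq\lambda_m\},\\
K&=\{y-2i\xi:y\in\overline\Omega,\ \xi\in\Gamma,\ (y,\xi/|\xi|)\notin O\}.
\end{align*}
Then $\#J_m\sim(2\pi)^{-n}|\Omega||\Gamma|\lambda_m^n$, while $|K|<2^n|\Omega||\Gamma|$. Given coefficients with $\sum_{j\in J_m}|b_j|^2=1$, consider
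$$
U_m(x,t,s)=\sum_{j\in J_m}b_je^{-sk_j^2/\lambda_m}u_j(x)e^{-ik_jt},\qquad\re s>0.
$$
By Lemma \ref{growth}, the sum of the absolute values of the terms is at most $e^{\lambda_m(H_1+o(1))}$, locally uniformly, where
$$
H_1=\max_{1/2\leq\kappa\leq1}\big(\kappa(|\im x|+\im t)-\kappa^2\re s\big)\ \leq\ H_2:=\frac{H(x,t)}{\re s}.
$$
Smallness of $(U_m)$ will refer to the parameter $\lambda_m$ and the weight $H_2$. By Lemma \ref{count}, after dropping finitely many $m$, we can choose the $b_j$ so that $U_m(\cdot,0,1)$ is small on $K$.

Let $M_m=\max_{j\in J_m}\sup_{B_{R_m}}|u_j|$, where $R_m\to\infty$ so slowly that $\log(1+M_m)=o(\lambda_m)$. Set $\varepsilon_m=e^{-\sqrt{\lambda_m}}/(1+M_m)$. The coefficients $a_j=\varepsilon_mb_j$ for $j\in J_m$, and $a_j=0$ otherwise, define an admissible wave $w$.

(ii) \emph{There is a singular ray in $\overline\Omega\times\Sp$.} Otherwise $w$ is analytic near $\overline\Omega\times\{0\}$, by Proposition \ref{rays} (i). Then for all $p$
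$$
\varepsilon_m(\lambda_m/2)^p\leq\|\partial_t^pw(\cdot,0)\|_{L^2(\Omega)}\leq C^{p+1}p!.
$$
Taking $p=\lfloor\lambda_m/2eC\rfloor$ contradicts $\log\varepsilon_m=o(\lambda_m)$.

(iii) \emph{If $x_0\in K$, then $(U_m)$ is small at $(x_0,0,1)$ as a function of all its variables.} Write $\lambda=\lambda_m$, $f=U_m(\cdot,0,1)$, $h=H_2(x_0,0,1)$ and $L=-1-\Delta/\lambda^2$. The operator $L$ multiplies $u_j$ by $k_j^2/\lambda^2-1\in[-3/4,0]$. Since $f$ is small at $x_0$, Cauchy's inequalities give $c>0$ and $C\geq1$ such that, near $x_0$ and for large $m$,
$$
|L^pf|\leq C^pe^{\lambda(h-c)}\qquad(p\leq\lambda).
$$
For any $\delta>0$ we also have, in a neighborhood of $x_0$ and for large $m$,
$$
|L^pf|\leq(3/4)^pe^{\lambda(h+\delta)}\qquad(p\geq0).
$$
Expand $\exp(-\lambda((s-1)\mu+it\sqrt\mu))=\sum c_p(\mu-1)^p$, so that $U_m=\sum c_pL^pf$. If $|s-1|+|t|\leq\delta/2$, then $|c_p|\leq(8/7)^pe^{\delta\lambda}$. Choose $\eta\in(0,1)$ with $(8C/7)^\eta\leq e^{c/2}$ and split the sum at $p=\eta\lambda$. We obtain
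$$
|U_m|\leq(\lambda+1)e^{\lambda(h-c/2+\delta)}+7(6/7)^{\eta\lambda}e^{\lambda(h+2\delta)}.
$$
The assertion follows by taking $\delta$ small.

(iv) \emph{A ray $\gamma=(y,\omega)\in(\overline\Omega\times\Sp)\setminus O$ is not singular.} For each $\kappa>0$ the family $(U_m)$ is small at $(y-2i\kappa\omega,0,1)$. This is (iii) if $\kappa\in[1/2,1]$, and otherwise $H_1<H_2$ at that point. On the curve $s\mapsto(y-2is\kappa\omega,0,s)$ the weight $H_2=\kappa^2\re s$ is harmonic. Lemma \ref{propag} then shows that $(U_m)$ is small at $(X_0,s)$ for every real $s>0$, where $X_0=(y-2i\omega,0)=X_\gamma(-2i)$.

Now $F_\lambda(X)=\sum_m\varepsilon_mU_m(X,\lambda_m/\lambda)$. At most two terms have $\lambda_m/\lambda\in[1/2,4]$. By compactness of this interval, they are bounded by $e^{\lambda(H(X)-c')}$ near $X_0$, for some $c'>0$ and all large $\lambda$. The other terms involve only frequencies with $\kappa=k_j/\lambda\notin(1/2,2)$, for which $2\kappa-\kappa^2\leq3/4$. Estimating their sum as in \eqref{weight}, we find that it is $O(e^{7\lambda/8})$ near $X_0$. Since $H(X_0)=1$, the family $(F_\lambda)$ is small at $X_0$.
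\end{proof}

\begin{cor}\label{real} If $y\in\Omega\setminus V$ and $\omega\in\Sp$, all zeros of $\zeta\mapsto\psi(y+\zeta\omega)$ are real.
\end{cor}
\begin{proof} Suppose that $\zeta_0$ is a non real zero. The function $(y',\zeta)\mapsto\psi(y'+\zeta\omega)$ has no multiple factors. So the discriminant of its Weierstrass polynomial at $(y,\zeta_0)$ is nonzero at real points $y'$ arbitrarily close to $y$. Such a ray $(y',\omega)$ has a simple non real zero, and so do all rays in a neighborhood $O$ of it. Propositions \ref{complex} and \ref{local} now contradict each other.
\end{proof}

\subsection{The real points of $V$}

\begin{prop}\label{convex} The set $V$ does not meet $\Omega$, $d\psi\neq0$ on $\partial\Omega$, and $\Omega$ is strictly convex.
\end{prop}
\begin{proof} Suppose that $V$ meets $\Omega$. Choose a point of $\Omega\setminus V$ closer to $V\cap\Omega$ than to $\partial\Omega$, and let $x$ be a nearest real point of $V$. By Lemma \ref{ball}, $V\cap\R^n$ is an analytic hypersurface near $x\in\Omega$. Let $\nu$ be a unit normal at $x$ and let $\delta>0$ be small. The ray $(x-\delta\nu,\nu)$ is reflected at $x$ into $(x+\delta\nu,-\nu)$. So a small neighborhood $O$ of the first ray is reflected into $(\Omega\times\Sp)\setminus O$. This contradicts Proposition \ref{local}.

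We may thus assume $\psi>0$ in $\Omega$. Lemma \ref{ball} gives $d\psi\neq0$ on $\partial\Omega$. Let $x\in\partial\Omega$, let $\nu$ be the outer normal and $\omega$ a unit tangent vector at $x$. As $\varepsilon\to0$,
$$
\varepsilon^{-2}\psi(x-\varepsilon^2\nu+\varepsilon\zeta\omega)\longrightarrow|\nabla\psi(x)|+\tfrac12\psi''(x)(\omega,\omega)\,\zeta^2
$$
locally uniformly in $\zeta\in\C$. Corollary \ref{real} and Hurwitz's theorem force $\psi''(x)(\omega,\omega)\leq0$. Being connected, $\Omega$ is therefore convex. Its boundary is compact and analytic, so it contains no segment.
\end{proof}

In particular $V\cap\R^n$ coincides with $\partial\Omega$ in a neighborhood of $\overline\Omega$.

Let $\Ray$ be the set of rays which meet $\Omega$ at some time. It is a connected open subset of $\R^n\times\Sp$. For $\gamma\in\Ray$, let $\beta\gamma$ be the reflection of $\gamma$ at the point where it leaves $\Omega$. The map $\beta$ is an analytic diffeomorphism of $\Ray$. Both $\beta$ and $\beta^{-1}$ preserve the singular rays of any admissible wave.

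\begin{lem}\label{billiard} Let $N\geq1$. There is no non empty open set $O\subset\Ray$ such that each $\gamma\in O$ satisfies $\gamma(t)=(\beta^N\gamma)(t)\in V\setminus\partial\Omega$ for some real $t$.
\end{lem}
\begin{proof} Let $\omega_i$ be the direction of $\beta^i\gamma$, and let $t_i$ be the time at which $\beta^{i-1}\gamma$ leaves $\Omega$. Then $t_1<\dots<t_N$ and
\begin{equation}\label{diff}
(\beta^N\gamma)(t)-\gamma(t)=\sum_{i=1}^N(t_i-t)(\omega_{i-1}-\omega_i).
\end{equation}
Fix $x\in\partial\Omega$ with outer normal $\nu$, and set
$$
c_i=(\omega_{i-1}-\omega_i)\cdot\nu,\qquad\tau=\frac{\sum c_it_i}{\sum c_i}.
$$
Let $\gamma_*$ be a ray tangent to $\partial\Omega$ at $\gamma_*(0)=x$. If $\gamma\in\Ray$ tends to $\gamma_*$, strict convexity shows that $t_1\to0$ and $\beta\gamma\to\gamma_*$. By iteration all $t_i$ tend to $0$ and all $N$ points of reflection tend to $x$. Each $\omega_{i-1}-\omega_i$ is a positive multiple of the outer normal at the corresponding point. Hence, on the open set $O'$ of rays of $\Ray$ close enough to $\gamma_*$, we have $c_i>0$ and $t_1\leq\tau\leq t_N$, and $\gamma(\tau)$ is close to $x$. In particular $\sum c_i\not\equiv0$.

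Suppose that $O$ exists. By \eqref{diff}, $\gamma(\tau)\in V\setminus\partial\Omega$ on the dense open part of $O$ where $\sum c_i\neq0$. The functions $c_i,t_i$ extend holomorphically to a connected complexification of $\Ray$. There the set $\{\sum c_i\neq0\}$ is connected, and $\psi(\gamma(\tau))$ is holomorphic on it because $\psi$ is entire. So $\psi(\gamma(\tau))$ vanishes identically. On $O'$ this gives $\gamma(\tau)\in\partial\Omega$, hence $\tau=t_1$. By analytic continuation $\tau=t_1$ wherever $\tau$ is defined, which contradicts $\gamma(\tau)\notin\partial\Omega$ on $O$.
\end{proof}

\begin{prop}\label{outer} We have $V\cap\R^n=\partial\Omega$.
\end{prop}
\begin{proof} The set $\Sigma=(V\cap\R^n)\setminus\partial\Omega$ is closed and disjoint from $\overline\Omega$. Suppose it is not empty. Fix $a\in\Omega$ and a nearest point $x\in\Sigma$, at distance $T$. By Lemma \ref{ball}, $d\psi(x)\neq0$, and the normal to $\Sigma$ at $x$ passes through $a$. The ray leaving $a$ towards $x$ is thus reflected back to $a$, which it reaches at time $2T$. On a small neighborhood $O_0\subset\Omega\times\Sp$ of this ray, reflection in $\Sigma$ near $x$ is a diffeomorphism $\sigma$ onto an open set of rays, and $(\sigma\gamma)(2T)\in\Omega$.

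By Poincar\'e's recurrence theorem for the billiard map, almost every backward billiard trajectory has infinite length. Choose $\gamma_1\in O_0$ such that this holds for $\sigma\gamma_1$. After finitely many reflections its backward trajectory has reached negative times, and this persists nearby. Shrinking $O_0$ around $\gamma_1$, we find $N_0$ such that each $\gamma\in O_0$ satisfies $\beta^{-N}\sigma\gamma\in\overline\Omega\times\Sp$ for some $N\in\{0,\dots,N_0\}$.

Let $\gamma\in O_0$ and let $O\subset O_0$ be an open neighborhood of $\gamma$. The wave given by Proposition \ref{local} has a singular ray $\gamma'\in O$. The rays $\beta^{-N}\sigma\gamma'$ are also singular, so one of them, with $N\leq N_0$, lies in $O$. Letting $O$ shrink to $\gamma$, we get $\sigma\gamma=\beta^N\gamma$ for some $N\leq N_0$. Here $N\neq0$, since $\sigma$ changes the direction.

Thus finitely many closed sets $\{\sigma=\beta^N\}$, $N\geq1$, cover $O_0$, and one of them has interior points. Since $\gamma$ and $\sigma\gamma$ are at the same point of $\Sigma$ at the same time, this contradicts Lemma \ref{billiard}.
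\end{proof}

\section{Characterization of ellipsoids}\label{s4}

We can now identify $V$ and prove the main result. The standing hypothesis on $J$ is dropped.

\subsection{Statement of the theorem}

\begin{teo}\label{main} Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with $C^\infty$ boundary, and let $(u_j)$ be a real orthonormal basis of Dirichlet eigenfunctions, ordered by frequency. The following conditions are equivalent.
\begin{itemize}
\item[(i)] $\Omega$ is an ellipsoid.
\item[(ii)] There is $C$ such that every Dirichlet eigenfunction $u$, of eigenvalue $k^2$, can be written
$$
u(x)=\int_{\Sp}e^{ikx\cdot\omega}g(\omega)\,d\omega,\qquad\|g\|_{L^2(\Sp)}\leq Ck^{n/2}\|u\|_{L^2(\Omega)}.
$$
\item[(iii)] Every solution of finite energy of the Dirichlet wave equation in $\Omega\times\R$ is the restriction of a distribution $w$ on $\R^{n+1}$ with $\Box w=0$.
\item[(iv)] There is a subexponential set of indices of upper density one.
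\end{itemize}
\end{teo}

\begin{cor} Suppose that $\Omega$ is not an ellipsoid. Then there are $R,c>0$ and a set of indices $j$ of positive lower density for which either $u_j$ does not extend to a solution of the Helmholtz equation in $\R^n$, or $\sup_{B_R}|u_j|\geq e^{ck_j}$.
\end{cor}
\begin{proof} Otherwise, for every $m$, the set $I_m$ of those $j$ for which $u_j$ extends and $\sup_{B_m}|u_j|<e^{k_j/m}$ has upper density one. Choose $N_m>mN_{m-1}$ with $\#(I_m\cap[1,N_m])\geq(1-1/m)N_m$. Then $\bigcup_mI_m\cap(N_{m-1},N_m]$ satisfies (iv).
\end{proof}

\subsection{Proof of the theorem}

\noindent(iv) $\Rightarrow$ (i). We may assume $0\in\Omega$ and $\psi(0)=1$. By Corollary \ref{real} and Propositions \ref{convex} and \ref{outer}, for each $\omega\in\Sp$ the function $\zeta\mapsto\psi(\zeta\omega)$ has exactly two zeros. They are simple, real and of opposite signs. We pass to complex directions by a growth argument of the kind used in \cite{SW80}. The function
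$$
M(z)=\frac1{2\pi}\int_0^{2\pi}\log|\psi(e^{i\varphi}z)|\,d\varphi
$$
is plurisubharmonic and invariant under $z\mapsto e^{i\varphi}z$. Jensen's formula gives $M(r\omega)\leq2\log^+(r/\delta)$ for $r>0$, where $\delta=\mathrm{dist}(0,\partial\Omega)$.

Up to a factor of modulus one, any $z\neq0$ has the form $ae_1+ibe_2$, with $a\geq b\geq0$ and $e_1,e_2$ real and orthonormal. This point lies on the disc
$$
\zeta\mapsto\tfrac12(a+b)\big((e_1+ie_2)+\zeta(e_1-ie_2)\big),\qquad|\zeta|\leq1,
$$
whose value at $\zeta=e^{2i\varphi}$ is $(a+b)e^{i\varphi}(e_1\cos\varphi+e_2\sin\varphi)$. The maximum principle gives $M(z)\leq2\log^+(2|z|/\delta)$. By Jensen's formula again, $\zeta\mapsto\psi(\zeta z)$ has at most two zeros, counted with multiplicity, for every $z\in\C^n$.

Let $\eta_1,\eta_2$ be their reciprocals, a missing zero being counted as $\eta_i=0$. By Hurwitz's theorem $s_1=\eta_1+\eta_2$ and $s_2=\eta_1\eta_2$ are continuous functions of $z$. They are holomorphic where $s_2\neq0$. So $s_2$ is entire by Rad\'o's theorem, and then $s_1$ is entire by Riemann's extension theorem. Being homogeneous, they are a linear form and a quadratic form. Both are real on $\R^n$, where $s_2$ is negative definite. Since $V=\{1-s_1+s_2=0\}$, the set $\partial\Omega=V\cap\R^n$ is an ellipsoid.\\

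\noindent(i) $\Rightarrow$ (ii). We use the symmetry which underlies Whittaker's integral equation for Mathieu functions \cite[Chapter XIX]{WW27}. Write $\Omega=\{Q>0\}$, where $Q(x)=1-|A^{-1}x|^2$ and $A$ is symmetric and positive definite. For an eigenfunction $f$ of eigenvalue $k^2$ set
$$
v(x)=\int_\Omega e^{ikx\cdot A^{-1}y}f(y)\,dy,\qquad u=Qv.
$$
Green's formula gives
$$
u(x)=-k^{-2}\int_{\partial\Omega}e^{ikx\cdot A^{-1}y}\,\partial_\nu f(y)\,dS(y).
$$
Since $A^{-1}\partial\Omega=\Sp$, the function $u$ has the required form. Rellich's estimate $\|\partial_\nu f\|_{L^2(\partial\Omega)}\leq Ck\|f\|_{L^2(\Omega)}$ shows that $\|g\|_{L^2(\Sp)}\leq Ck^{-1}\|f\|_{L^2(\Omega)}$. As $u$ vanishes on $\partial\Omega$, the map $f\mapsto u|_\Omega$ is an endomorphism of the eigenspace. It remains to prove
\begin{equation}\label{lower}
\|f\|_{L^2(\Omega)}\leq Ck^{n/2+1}\|u\|_{L^2(\Omega)},
\end{equation}
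which also shows that this endomorphism is bijective.

Let $\|\cdot\|$ be the norm of $L^2(\R^n)$. Extend $f$ by zero, so that $f\in H^1(\R^n)$ and $\|\nabla f\|=k\|f\|$. Plancherel's theorem gives
$$
\|v\|=c\,k^{-n/2}\|f\|,\qquad\||A^{-1}x|\,v\|=\|v\|,\qquad\|\nabla v\|\leq k\|v\|.
$$
Hence $\int_{\R^n}Q|v|^2=0$, and therefore
$$
\int_{\R^n}|Q||v|^2=2\int_\Omega Q|v|^2\leq2\|u\|_{L^2(\Omega)}\|v\|.
$$
On a half-line from the origin we have $r^{n-1}|v|^2\leq2\int_r^\infty|v||\nabla v|s^{n-1}ds$. For $\delta\leq1/2$, the set $\{|Q|<\delta\}$ meets the half-line in an interval of length at most $C\delta$. So $\int_{|Q|<\delta}|v|^2\leq2C\delta k\|v\|^2$. With $\delta$ a small multiple of $1/k$, we get $\|v\|^2\leq Ck\int|Q||v|^2$. Thus $\|v\|\leq Ck\|u\|_{L^2(\Omega)}$, which is \eqref{lower}.\\

\noindent(ii) $\Rightarrow$ (iii). A solution of finite energy is a sum $\sum(a_je^{-ik_jt}+b_je^{ik_jt})u_j$ with bounded coefficients. By (ii), $|u_j|\leq Ck_j^{n/2}$ on $\R^n$. So the series is a time derivative, of high order, of a series of free waves converging uniformly on $\R^{n+1}$.\\

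\noindent(iii) $\Rightarrow$ (iv). By Holmgren's theorem, a solution of $\Box w=0$ in $\R^{n+1}$ which vanishes on $\Omega\times\R$ is zero. So for each sequence $a$ with $\|a\|^2=\sum k_j^2|a_j|^2<\infty$, the wave $\sum a_ju_je^{-ik_jt}$ has a unique extension $Ea$. The linear map $E$ has closed graph. It is therefore continuous, by the closed graph theorem for maps from a Banach space to $\mathcal D'(\R^{n+1})$. Hence for each compact set there are $C,N$ such that
$$
|\langle Ea,\varphi\rangle|\leq C\|a\|\,\|\varphi\|_{C^N}
$$
for all test functions $\varphi$ supported in it.

Let $a$ have $j$-th term $1$ and all other terms $0$. By uniqueness $(\partial_t+ik_j)Ea=0$. So $Ea=u_j(x)e^{-ik_jt}$, for an extension of $u_j$ solving the Helmholtz equation in $\R^n$. Fix a test function $\varphi_0\geq0$, not identically zero, radial in $x$ and supported very near the origin. Take $\varphi=\varphi_0(k_j(x-x_0),k_jt)$. The mean value property gives $\langle Ea,\varphi\rangle=c\,k_j^{-n-1}u_j(x_0)$, with $c\neq0$ independent of $j$ and $x_0$. Thus $\sup_{B_R}|u_j|$ grows at most polynomially in $k_j$, and the set of all indices is subexponential.\qed

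\end{document}
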